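\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{quest}[equation]{Question}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\vi}{\textup{\textsf{(i)}}\ }
\newcommand{\vii}{\textup{\textsf{(ii)}}\ }
\newcommand{\viii}{\textup{\textsf{(iii)}}\ }

\title{Invariant transverse measures on K\"ahler laminations\\ with nef anticanonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
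\maketitle

\begin{abstract}
Let $X$ be a compact space laminated by K\"ahler manifolds of any dimension. We show that if the canonical bundle of the leaves is trivial, or more generally if its dual is nef, then $X$ carries an invariant transverse measure. In fact, every harmonic measure on $X$ is invariant. No ambient manifold and no transverse differentiability are needed. The proof rests on a heat kernel estimate for K\"ahler manifolds whose Ricci form is bounded below modulo $\ddb$ of a bounded function.

For leaves of complex dimension one, the existence of an invariant measure follows from a theorem of Candel \cite{C1}. In higher dimension, the closest earlier work is that of Demailly--Peternell--Schneider \cite{DPS} on coverings of compact K\"ahler manifolds.
\end{abstract}

\section{Introduction}

\subsection{Main result}
Let $X$ be a compact metrizable space and let $n\geq1$. A structure of \emph{lamination} of dimension $n$ on $X$ is an atlas of charts $B\times S$, where $B\subset\C^n$ is a ball and $S$ is a locally compact space. The transition maps are required to have locally the form $(z,s)\mapsto(z'(z,s),s'(s))$, with $z'$ holomorphic in $z$. The plaques $B\times\{s\}$ glue into connected complex manifolds, the leaves. A function, or a tensor along the leaves, is called \emph{smooth} if all its derivatives in $z,\bar z$ exist and are continuous in $(z,s)$.

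Fix a smooth $(1,1)$-form $\om$ along the leaves that restricts to a K\"ahler form on each leaf. We call $(X,\om)$ a \emph{K\"ahler lamination}. Write $K$ for the canonical bundle of the leaves. We say that $K^{-1}$ is \emph{nef} if, for every $\ka>0$, it has a smooth Hermitian metric whose curvature along the leaves is at least $-\ka\om$. Equivalently, for every $\ka>0$ there is a smooth real function $f$ such that
\begin{equation}\label{hyp}
\Ric(\om)+\ddb f\ \geq\ -\ka\,\om .
\end{equation}
The basic example is a \emph{Calabi--Yau lamination}, where $K$ has a continuous nowhere vanishing section that is holomorphic along the leaves. In that case \eqref{hyp} holds with $\ka=0$.

Let $dV$ and $\Delta$ denote the Riemannian volume and the Laplacian of the leaves. A probability measure $m$ on $X$ is \emph{harmonic} if $\int\Delta\varphi\,dm=0$ for all smooth functions $\varphi$. Such measures always exist, by Garnett \cite{G}. We call $m$ \emph{invariant} if in each chart it has the form $dV(z)\,d\nu(s)$. The measures $\nu$ are then preserved by holonomy, that is, they form an \emph{invariant transverse measure}. Many laminations have no such measure.

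The problem we address is whether every Calabi--Yau lamination has an invariant transverse measure. We answer it affirmatively, in the following stronger form.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler lamination such that $K^{-1}$ is nef. Then:

\vi Every nonempty closed union of leaves supports a nonzero invariant transverse measure.

\vii Every harmonic measure on $X$ is invariant.

\viii On every leaf, and on every covering of a leaf, the bottom of the spectrum of $-\Delta$ is zero.
\end{thm}

The theorem is deduced from a statement about a single manifold. A K\"ahler manifold $(M,\om)$ has \emph{bounded geometry} if each point is the centre of a holomorphic chart onto the unit ball in which the matrix of $\om$, its inverse, and its derivatives of each order are bounded independently of the point. We write $C^\infty_b(M)$ for the space of real functions that are bounded together with each of their covariant derivatives. Let $p_t(x,y)$ be the heat kernel of $\partial_t-\Delta$, let $\lambda_0(M)$ be the bottom of the spectrum of $-\Delta$, and put
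$$H_t(x)=-\int_M p_t(x,y)\log p_t(x,y)\,dV(y).$$

\begin{thm}\label{ent}
Let $(M,\om)$ be a connected K\"ahler manifold of dimension $n$ with bounded geometry. Suppose that \eqref{hyp} holds for some $f\in C_b^\infty(M)$ and some $\ka\geq0$. Then:

\vi $\ \limsup_{T\to\infty}\ \sup_{x\in M}\ H_T(x)/T\ \leq\ n(2n-1)\ka$.

\vii $\ \lambda_0(M)\leq n(2n-1)\ka/4$.

\viii If $\ka=0$, there is a constant $C$ such that
$$H_T(x)\leq n\log T+C\sqrt{\log T}\qquad\text{for all } x\in M,\ T\geq2 .$$
\end{thm}

The bounds in (i) and (ii) do not depend on $f$. This is what allows us to treat the nef case, where $f$ may become large as $\ka\to0$. The leading term in (iii) is that of $\C^n$, so it is optimal. Examples, including one which shows that the K\"ahler condition cannot be dropped, are given in \S\ref{Exam}.

\medskip
For $n=1$, Theorem \ref{main}(i) follows from Candel's uniformization theorem \cite{C1}, which produces a metric of curvature $-1$ when there is no invariant measure. If the leaves themselves have nonnegative Ricci curvature, it follows from Bishop's inequality and Plante's theorem \cite{P} on leaves of subexponential growth. There is also a volume comparison theorem for the Ricci tensor modified by the \emph{real} Hessian of a bounded function \cite{WW}. It does not apply to \eqref{hyp}, which controls only the complex Hessian.

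In higher dimension the problem has arisen for holomorphic foliations with numerically trivial canonical bundle on compact K\"ahler manifolds. Structure theorems are available on non-uniruled projective manifolds \cite{LPT}, and for numerically flat foliations or foliations of dimension two on projective manifolds \cite{DPPT1}. In \cite[\S3.2 and \S4.2]{DPPT2}, the existence of a closed positive current directed by the foliation is taken as a hypothesis. These works use the Hodge theory or the birational geometry of the ambient manifold. To our knowledge, Theorem \ref{main}(i) is new for laminations in every dimension $n\geq2$.

Demailly, Peternell and Schneider \cite{DPS} proved that the fundamental group of a compact K\"ahler manifold with nef anticanonical bundle has subexponential growth. We take from them the Monge--Amp\`ere equation of \S\ref{MA}, its combination with Bishop's inequality, and the averaging over segments in \S\ref{loc}. They compare the new metric $\om'$ with $\om$ through the identity $\int\om'\wedge\om^{n-1}=\int\om^n$, which comes from Stokes' formula. On a lamination, Stokes' formula requires the very measure we are trying to construct. We replace it by an average along the heat flow. The comparison of entropy with a first moment in \S\ref{sec3} goes back to Nash \cite{N}; here the two quantities are computed with different metrics. The relation of entropy to invariant measures is due to Kaimanovich \cite{K}, and its relation to $\lambda_0$ to Ledrappier \cite{L}. We prove the versions of these relations that we need.

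\subsection{Construction of the invariant measure}\label{constr}
Choose $x\in X$ and let $L$ be the leaf through $x$. For $T>1$, define a probability measure $m_{x,T}$ on $X$ by
\begin{equation}\label{avg}
\int\varphi\,dm_{x,T}=\frac1{T-1}\int_1^T P_t\varphi(x)\,dt,
\qquad P_t\varphi(x)=\int_L p_t(x,y)\varphi(y)\,dV(y).
\end{equation}
We will show that every weak limit of these measures, as $T\to\infty$, is invariant. The failure of $m_{x,T}$ to be invariant is controlled by $H_T(x)/T$, see Lemma \ref{div}.

To bound $H_T(x)$, we deform $\om$ to a metric $\om'=\om+\ddb u$ with $\Ric(\om')\geq-\ka\om'$ and $u$ bounded. Bishop's inequality controls the volume of $\om'$-balls. We have no pointwise comparison of $\om'$ with $\om$ that is uniform in $\ka$. However, $\tr_\om\om'=n+\frac12\Delta u$, and the long time average of $P_t\Delta u$ tends to zero because $u$ is bounded. This is enough to control how fast the heat kernel of $\om$ spreads in the metric $\om'$.

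\subsection*{Notation.}
Unless they carry a prime, norms, gradients, distances $d$ and balls $B(y,r)$ refer to $\om$. Primed symbols refer to $\om'$. We have $\Delta=\dv\nabla=2\tr_\om\ddb$. For a bounded function we put $\osc f=\sup f-\inf f$. The letter $C$ denotes a positive constant that may change from line to line.

\subsection{A question on volume growth}
Theorem \ref{ent}(iii) says that, as far as entropy is concerned, $M$ is no larger than $\C^n$ to leading order. It does not bound the volume of balls, since diffusion may miss most of a ball. We have not been able to answer the following.

\begin{quest}
In the setting of Theorem \ref{ent} with $\ka=0$, is the volume of $B(x,R)$ bounded by $CR^{2n}$?
\end{quest}

\section{Existence of the auxiliary metric.}\label{sec2}

\subsection{Analytic setup}\label{setup}
In \S\ref{sec2} and \S\ref{sec3}, $(M,\om)$ is a connected K\"ahler manifold of dimension $n$ with bounded geometry. It is complete, its injectivity radius is positive, and its curvature is bounded together with each covariant derivative. The volume of balls grows at most exponentially, uniformly in the centre.

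We use the following standard facts, see \cite{CLY}, \cite{LY}. The heat kernel is smooth and positive, and $\int p_t(x,y)\,dV(y)=1$. For each compact interval $J\subset(0,\infty)$ there is a constant $C$ such that, for $t\in J$ and $x,y\in M$,
\begin{equation}\label{gauss}
p_t(x,y)\geq C^{-1}e^{-Cd(x,y)^2},\qquad
\big(p_t+|\nabla_y p_t|+|\Delta_y p_t|\big)(x,y)\leq Ce^{-d(x,y)^2/C}.
\end{equation}
It follows that $|\log p_t(x,y)|\leq C(1+d(x,y)^2)$ for $t\in J$. In particular, $H_1$ is a bounded function on $M$.

We also need the theorem of Cheng and Yau \cite[Theorem 4.4]{CY}, in the following form. \emph{For every $\ka>0$ and $F\in C_b^\infty(M)$ there exist $u\in C_b^\infty(M)$ and $c>1$ such that}
$$(\om+\ddb u)^n=e^{\ka u+F}\om^n,\qquad c^{-1}\om\leq\om+\ddb u\leq c\,\om .$$
The constant $c$ will not enter any of our estimates.

\subsection{The Monge--Amp\`ere equation}\label{MA}
Let $\mathbb H$ be the real hyperbolic space of dimension $2n$, scaled so that its Ricci curvature is $-1$, and let $o\in\mathbb H$. Its volume density in polar coordinates is a constant multiple of $\sinh^{2n-1}(r/\sqrt{2n-1})$. Therefore
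$$\Phi(s):=\int_{\mathbb H}e^{-s\,d_{\mathbb H}(o,y)}\,dV_{\mathbb H}(y)$$
is finite for $s>\sqrt{2n-1}$.

\begin{prop}\label{exist}
Suppose that \eqref{hyp} holds with $\ka>0$ and $f\in C_b^\infty(M)$, and put $A=\osc f$. Then there is a K\"ahler form $\om'=\om+\ddb u$, uniformly equivalent to $\om$, with $u\in C_b^\infty(M)$, such that:

\vi $\osc u\leq A/\ka$.

\vii For all $z\in M$ and $a>\sqrt{(2n-1)\ka}$,
$$\int_M e^{-a\,d'(z,y)}\,dV(y)\ \leq\ e^{A}\,\ka^{-n}\,\Phi(a/\sqrt\ka).$$
\end{prop}

\begin{proof}
Use the theorem of Cheng and Yau to solve
\begin{equation}\label{maeq}
(\om')^n=e^{\ka u-f}\om^n .
\end{equation}
The curvature of $\om$ is bounded, so Omori's maximum principle \cite{O} applies. It gives points $x_j$ with $u(x_j)\to\sup u$ and $\ddb u\leq\om/j$ at $x_j$. Evaluating \eqref{maeq} at these points yields $\ka\sup u\leq\sup f$. The same principle applied to $-u$ yields $\ka\inf u\geq\inf f$. This proves (i), and it also shows that
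$$dV=e^{f-\ka u}\,dV'\leq e^A\,dV'.$$

Next, \eqref{maeq} and \eqref{hyp} give
$$\Ric(\om')=\Ric(\om)+\ddb f-\ka\,\ddb u\ \geq\ -\ka\om-\ka\,\ddb u=-\ka\,\om'.$$
The metric $\om'$ is complete. By Bishop's comparison theorem, its volume density in polar coordinates about $z$ is at most that of $\mathbb H$ with distances multiplied by $\ka^{-1/2}$. Hence
$$\int_M e^{-a\,d'(z,y)}\,dV'(y)\leq\ka^{-n}\,\Phi(a/\sqrt\ka),$$
and (ii) follows.
\end{proof}

\subsection{Local estimates}\label{loc}
The metric $\om'$ may be very large near a given point $x$. For this reason we will measure $\om'$-distances from a suitable nearby point. Put
\begin{equation}\label{tau}
\tau:=\tr_\om\om'=n+\tfrac12\Delta u .
\end{equation}
The eigenvalues of $\om'$ with respect to $\om$ are positive and add up to $\tau$. Thus $\om'\leq\tau\om$.

\begin{lemma}\label{centre}
There is a constant $C$, depending only on $(M,\om)$, with the following property. For every K\"ahler form $\om'=\om+\ddb u$ with $u\in C_b^\infty(M)$, and every $x\in M$, there is a point $z\in M$ such that
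$$\int_M d'(z,y)\,p_1(x,y)\,dV(y)\ \leq\ C\,(1+\osc u)^{1/2}.$$
\end{lemma}

\begin{proof}
Put $\Lambda=(1+\osc u)^{1/2}$. Fix $r>0$ so small that normal coordinates are defined on every ball $B(y,4r)$, and the metric is uniformly comparable there to the Euclidean one. Choose a function $0\leq\chi\leq1$ with compact support in $B(y,4r)$, equal to $1$ on $B:=B(y,3r)$, and with $|\Delta\chi|\leq C$. By \eqref{tau} and integration by parts,
$$\int_B\tau\,dV\leq\int\chi\,\tau\,dV=n\int\chi\,dV+\frac12\int(u-\inf u)\,\Delta\chi\,dV\leq C\Lambda^2 .$$

In normal coordinates $B$ is a Euclidean ball. For $v,w\in B$, measuring the $\om'$-length of the segment from $v$ to $w$ gives
$$d'(v,w)\leq C\int_0^1\tau\big((1-s)v+sw\big)^{1/2}\,ds .$$
Integrate this over $B\times B$. For $s\geq\frac12$ fix $v$, and take $(1-s)v+sw$ as a new variable in place of $w$. This costs a factor at most $2^{2n}$. For $s\leq\frac12$ exchange the roles of $v$ and $w$. Using the Cauchy--Schwarz inequality, we obtain
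\begin{equation}\label{seg}
\iint_{B\times B}d'(v,w)\,dV(v)\,dV(w)\leq C\int_B\tau^{1/2}\,dV\leq C\Lambda .
\end{equation}

For probability measures $\mu,\nu$ on $M$ put $D(\mu,\nu)=\iint d'\,d\mu\,d\nu$. This quantity satisfies the triangle inequality. Let $\mu_y$ be the normalized volume measure on $B(y,r)$. By \eqref{seg}, we have $D(\mu_{y_1},\mu_{y_2})\leq C\Lambda$ whenever $d(y_1,y_2)\leq2r$. Subdividing a minimizing geodesic, we deduce
$$D(\mu_x,\mu_y)\leq C\Lambda\,(1+d(x,y))\qquad\text{for all } y\in M.$$

Let $\{y_j\}$ be a maximal $r$-separated subset of $M$. The balls $B(y_j,r)$ cover $M$, so \eqref{gauss} gives
$$p_1(x,\cdot)\,dV\leq C\sum_j e^{-d(x,y_j)^2/C}\,\mu_{y_j}.$$
The number of points $y_j$ in $B(x,R)$ is at most $Ce^{CR}$. Consequently $D(\mu_x,\,p_1(x,\cdot)\,dV)\leq C\Lambda$. The left side is the $\mu_x$-average, over $z$, of the integral in the statement. So some $z\in B(x,r)$ has the required property.
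\end{proof}

\section{An entropy inequality}\label{sec3}

\subsection{Derivatives along the heat flow}
Fix $x\in M$ and abbreviate $p_t=p_t(x,\cdot)$ and $H_t=H_t(x)$. In this section, integrals over $M$ are taken with respect to $dV$. Put
$$I_t=\int_M\frac{|\nabla p_t|^2}{p_t}.$$

\begin{lemma}\label{ident}
The following hold for $t>0$.
\begin{enumerate}
\item $I_t$ is finite and $\frac{d}{dt}H_t=I_t$.
\item If $\rho$ is a Lipschitz function, then
$\frac{d}{dt}\int\rho\,p_t\leq I_t^{1/2}\big(\int|\nabla\rho|^2p_t\big)^{1/2}$.
\item If $u\in C_b^\infty(M)$, then $\frac{d}{dt}\int u\,p_t=\int(\Delta u)\,p_t$.
\item If $V$ is a bounded smooth vector field with bounded divergence, then
$\big|\int(\dv V)\,p_t\big|\leq\|V\|_\infty\,I_t^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds \eqref{gauss} and the exponential bound on volumes justify differentiation under the integral sign in (1)--(3). The derivatives so obtained are continuous in $t$. To integrate by parts, we insert compactly supported $1$-Lipschitz functions $\chi_R$ that increase to $1$ and equal $1$ on $B(x,R)$.

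For (1), we have $\frac{d}{dt}H_t=-\int(1+\log p_t)\Delta p_t$ and
$$-\int\chi_R\,(1+\log p_t)\,\Delta p_t=\int\chi_R\frac{|\nabla p_t|^2}{p_t}+\int(1+\log p_t)\,\langle\nabla\chi_R,\nabla p_t\rangle .$$
The last term tends to zero by \eqref{gauss}. Monotone convergence then gives (1).

In the same way,
$$\int\rho\,\Delta p_t=-\int\langle\nabla\rho,\nabla p_t\rangle,\qquad
\int u\,\Delta p_t=\int(\Delta u)\,p_t,\qquad
\int(\dv V)\,p_t=-\int\langle V,\nabla p_t\rangle .$$
The second identity gives (3). The other two give (2) and (4), by the Cauchy--Schwarz inequality for the probability measure $p_t\,dV$.
\end{proof}

\subsection{Entropy and the first moment}
The next proposition is the main step of the proof.

\begin{prop}\label{key}
Suppose that \eqref{hyp} holds with $\ka>0$ and $f\in C_b^\infty(M)$, and put $A=\osc f$. Let $a>\sqrt{(2n-1)\ka}$. Then, for all $x\in M$ and $T\geq1$,
$$H_T(x)-H_1(x)\ \leq\ b+\gamma\sqrt b+\gamma^2,$$
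where
$$\gamma=a\Big(nT+\frac{A}{2\ka}\Big)^{1/2},\qquad
b=\log^+\!\big(\ka^{-n}\Phi(a/\sqrt\ka)\big)+A+Ca\Big(1+\frac A\ka\Big)^{1/2}+C,$$
and $C$ depends only on $(M,\om)$.
\end{prop}

\begin{proof}
Take $\om'$ and $u$ from Proposition \ref{exist}, and then $z$ from Lemma \ref{centre}. Put
$$\rho=d'(z,\cdot),\qquad R_t=\int\rho\,p_t,\qquad E=H_T-H_1=\int_1^TI_t\,dt\geq0 .$$
By Lemma \ref{centre} and Proposition \ref{exist}(i), we have $R_1\leq C(1+A/\ka)^{1/2}$.

We first bound the moment in terms of the entropy. The function $\rho$ is Lipschitz for $\om$, since the two metrics are uniformly equivalent. It is $1$-Lipschitz for $\om'$, and $\om'\leq\tau\om$. Hence $|\nabla\rho|^2\leq\tau$ almost everywhere. By \eqref{tau} and Lemma \ref{ident}(3),
$$\int_1^T\Big(\int\tau\,p_t\Big)dt=n(T-1)+\frac12\Big(\int u\,p_T-\int u\,p_1\Big)\leq nT+\frac{A}{2\ka}.$$
Now integrate Lemma \ref{ident}(2) over $[1,T]$ and apply the Cauchy--Schwarz inequality in $t$. We get
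\begin{equation}\label{moment}
R_T\leq R_1+\Big(nT+\frac A{2\ka}\Big)^{1/2}\sqrt E .
\end{equation}

Next we bound the entropy in terms of the moment. By Jensen's inequality and Proposition \ref{exist}(ii),
\begin{equation}\label{gibbs}
H_T-aR_T=\int p_t\log\frac{e^{-a\rho}}{p_t}\bigg|_{t=T}\leq\log\int e^{-a\rho}\leq A+\log\big(\ka^{-n}\Phi(a/\sqrt\ka)\big).
\end{equation}

Combine \eqref{moment} and \eqref{gibbs} with the bound on $R_1$ and with $H_1\geq-C$. The result is
$$E\leq b+\gamma\sqrt E .$$
This forces $\sqrt E\leq\gamma+\sqrt b$. Substituting this bound into the right side finishes the proof.
\end{proof}

\section{Proofs of main results}

\subsection{A criterion for invariance}\label{crit}
The first lemma is a form of Sullivan's description of invariant transverse measures as closed currents \cite{S}.

\begin{lemma}\label{stokes}
A probability measure $m$ on a compact lamination with a smooth leafwise Hermitian metric is invariant if and only if $\int\dv V\,dm=0$ for every smooth real vector field $V$ tangent to the leaves.
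\end{lemma}

\begin{proof}
If $m$ is invariant, use a smooth partition of unity and apply Stokes' formula on the plaques.

Conversely, work in a chart $B\times S$. Write $dV=J(z,s)\,d\lambda(z)$, where $\lambda$ is Lebesgue measure. Let $\partial_j$ be a real coordinate vector field on $B$, let $\varphi\in C_c^\infty(B)$ and let $\psi\in C_c(S)$. The field $V=J^{-1}\varphi\psi\,\partial_j$ has divergence $J^{-1}\psi\,\partial_j\varphi$. So, for fixed $\psi$, all first derivatives of the distribution $\varphi\mapsto\int\varphi\psi J^{-1}dm$ vanish. This distribution is therefore a constant $\nu(\psi)$ times $\lambda$. The functional $\nu$ is linear and positive, so it is a measure on $S$, and $m=dV\,d\nu$.
\end{proof}

\begin{lemma}\label{div}
Let $M$ be a connected K\"ahler manifold with bounded geometry, and let $V$ be a bounded smooth vector field with bounded divergence. For $x\in M$ and $T>1$,
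$$\Big|\frac1{T-1}\int_1^TP_t(\dv V)(x)\,dt\Big|\leq\|V\|_\infty\Big(\frac{H_T(x)-H_1(x)}{T-1}\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Average Lemma \ref{ident}(4) over $[1,T]$. Then apply the Cauchy--Schwarz inequality and Lemma \ref{ident}(1).
\end{proof}

\subsection{Proof of Theorem \ref{ent}: entropy and spectrum}\label{pfent}
If \eqref{hyp} holds for some $\ka$, then it holds for all larger $\ka$ with the same $f$. Thus, in proving (i), we may assume $\ka>0$. Fix $a>\sqrt{(2n-1)\ka}$ and apply Proposition \ref{key}. The number $b$ is independent of $x$ and $T$, and $\gamma^2/T\to na^2$ as $T\to\infty$. Since $H_1$ is bounded, we find
$$\limsup_{T\to\infty}\ \sup_{x\in M}\ H_T(x)/T\leq na^2 .$$
Letting $a$ decrease to $\sqrt{(2n-1)\ka}$ gives (i).

For (ii), note that $\sqrt{p_t}$ has $L^2$-norm $1$ and Dirichlet integral $I_t/4$. Since $M$ is complete, compactly supported functions are dense in the Sobolev space $W^{1,2}(M)$. Therefore $4\lambda_0(M)\leq I_t$ for all $t$. Averaging over $[1,T]$, we obtain
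$$4\lambda_0(M)\leq\frac{H_T(x)-H_1(x)}{T-1},$$
so (ii) follows from (i).

For (iii), let $T\geq2$ be given. We apply Proposition \ref{key} with $\ka=1/T$ and $a=\sqrt{2n/T}$. The function $f$, and hence $A$, does not depend on $T$. We have
$$\gamma^2=n(2n+A),\qquad a\,(1+A/\ka)^{1/2}\leq\sqrt{2n(1+A)},\qquad \ka^{-n}\Phi(a/\sqrt\ka)=T^n\,\Phi(\sqrt{2n}).$$
So $\gamma$ is constant and $b\leq n\log T+C$, where $C$ now depends on $A$ as well. This proves (iii).\qed

\subsection{Proof of Theorem \ref{main}: invariant measures}
Since $X$ is compact, every leaf has bounded geometry, and smooth functions on $X$ restrict to functions in $C_b^\infty$. The same is true on every connected covering of a leaf. Since $K^{-1}$ is nef, Theorem \ref{ent} applies to each of these manifolds with every $\ka>0$. Part (ii) of that theorem gives Theorem \ref{main}(iii). Part (i) shows that $(H_T(x)-H_1(x))/(T-1)\to0$ for every $x\in X$.

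Let $V$ be a smooth vector field tangent to the leaves. Both $V$ and $\dv V$ are continuous on $X$, hence bounded. By Lemma \ref{div}, the measures \eqref{avg} satisfy
\begin{equation}\label{lim}
\lim_{T\to\infty}\int\dv V\,dm_{x,T}=0\qquad\text{for every }x\in X .
\end{equation}

Let $Y\subset X$ be a nonempty closed union of leaves and take $x\in Y$. The measures $m_{x,T}$ are supported in the compact set $Y$, so they have a weak limit $m$ along some sequence $T\to\infty$. By \eqref{lim} and Lemma \ref{stokes}, the probability measure $m$ is invariant. This proves (i).

Finally, let $m$ be any harmonic measure. We use Garnett's theorem, see \cite{G}, \cite{C2}: \emph{the operators $P_t$ form a strongly continuous semigroup on $C(X)$, and a harmonic measure $m$ satisfies $\int P_t\varphi\,dm=\int\varphi\,dm$ for all $\varphi\in C(X)$ and $t>0$.} It gives
$$\int\dv V\,dm=\int\Big(\int\dv V\,dm_{x,T}\Big)\,dm(x)\qquad\text{for all }T>1 .$$
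The inner integral is bounded by $\|\dv V\|_\infty$, and it tends to zero pointwise by \eqref{lim}. By dominated convergence, $\int\dv V\,dm=0$. Lemma \ref{stokes} now proves (ii).\qed

\section{Examples.}\label{Exam}

\subsection{Holomorphic foliations}
Let $\mathcal F$ be a regular holomorphic foliation of dimension $n$ on a compact K\"ahler manifold $Z$, with $0<n<\dim Z$. Suppose that $K_{\mathcal F}^{-1}$ is nef along the leaves of some nonempty closed invariant subset. No regularity of this subset is required. By Theorem \ref{main}, it supports an invariant transverse measure.

Integration over the plaques against this measure defines a nonzero closed positive current that is strongly directed by $\mathcal F$, in the terminology of \cite[\S3.2]{DPPT2}. It is shown there that, in the presence of such a current, the restriction map
$$H^n(Z,\Omega_Z^n)\longrightarrow H^n(Z,K_{\mathcal F})$$
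is nonzero. Thus this conclusion holds for every foliation as above.

\subsection{K\"ahler forms with a bounded primitive}
The next statement gives an explicit lower bound for the constant $\ka$ in \eqref{hyp}.

\begin{prop}\label{prim}
In the setting of Theorem \ref{ent}, suppose that $\om=d\theta$ for a bounded smooth real $1$-form $\theta$. Then
$$\ka\ \geq\ \frac{n}{(2n-1)\,\|\theta\|_\infty^2}.$$
\end{prop}

\begin{proof}
Define a vector field $V$ by $\iota_V\om=\theta$. Then $|V|=|\theta|$, and the Lie derivative of $\om$ along $V$ is $\om$. Hence $\dv V=n$. Lemma \ref{div} and Theorem \ref{ent}(i) give $n\leq\|\theta\|_\infty\sqrt{n(2n-1)\ka}$.
\end{proof}

On the upper half-plane with curvature $-1$ we may take $\ka=1$, $f=0$ and $\theta=dx/y$, and we have $\lambda_0=1/4$. So for $n=1$ equality can occur in Proposition \ref{prim} and in Theorem \ref{ent}(ii). By the argument of \S\ref{pfent}, it then occurs in Theorem \ref{ent}(i) too. We do not claim that the constant $n(2n-1)$ is optimal for $n\geq2$.

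\subsection{Hermitian laminations need not have an invariant measure}
For $n=1$ every Hermitian metric is K\"ahler. For $n=2$, a classical homogeneous foliation shows that Theorem \ref{main} fails without the K\"ahler condition.

Let $\Gamma\subset SL_2(\C)$ be a cocompact lattice and put $X=\Gamma\backslash SL_2(\C)$. The subgroup $G$ of upper triangular matrices acts locally freely on $X$ by right translations. Its orbits form a holomorphic foliation of dimension $2$.

\begin{claim}
The canonical bundle of this foliation is holomorphically trivial, but there is no nonzero invariant transverse measure.
\end{claim}

\begin{proof}
A basis of the Lie algebra of $G$ gives a global holomorphic frame of the tangent bundle of the leaves. This trivializes the canonical bundle. Declare the frame to be orthonormal. The volume on the leaves is then induced by a left Haar measure on $G$.

Let $V$ be the real vector field whose flow is right translation by $\operatorname{diag}(e^t,e^{-t})$. The modular character of $G$ is nontrivial on these matrices, so $\dv V$ is a nonzero constant. By Lemma \ref{stokes}, no probability measure on $X$ is invariant.
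\end{proof}

\end{document}
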